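\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tor}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\G}{\mathsf G}
\newcommand{\M}{\mathsf M}
\newcommand{\T}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\D}{\mathsf D}
\newcommand{\B}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sP}{\mathsf P}
\newcommand{\W}{\mathsf W}
\newcommand{\U}{\mathsf U}
\newcommand{\se}{\mathsf e}
\newcommand{\sd}{\mathsf d}
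\newcommand{\jw}{\mathrm j_w}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capty}{cap}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\parskip=2mm
\parindent=0mm

\title[Diffusion and delocalization for crushed ice]{Diffusion and delocalization for the random crushed ice problem on all polynomial scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A_\eps$ be the Dirichlet Laplacian on a three-dimensional torus of side $L$ with many tiny identical holes. The centres of the holes form a Poisson process of intensity $\eps^{-3}$, and each hole has capacity $q\eps^3$. For fixed $L$ the operator $\A_\eps$ is known to approach $-\Delta+q$. We describe it at energies above $q$ far beyond the mean free path, which is of order $\eps^{-3}$: the side $L$ may be an arbitrarily large power of $1/\eps$. We prove that, with high probability, all eigenfunctions in a compact energy interval are spread over essentially the whole torus. We also prove that the squared modulus of the Green function is close in operator norm to the resolvent of an explicit diffusion operator. This gives time-averaged quantum diffusion up to every fixed power of the mean free time. The proof inserts the holes one at a time and follows a Riccati equation for a Dirichlet form.

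\medskip
\noindent\emph{Keywords:} crushed ice problem; homogenization; operator estimates; quantum diffusion; delocalization
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Dirichlet Laplacian $\A_\eps$ in a three-dimensional domain with a large number of tiny holes, the \emph{crushed ice problem}. We first recall what homogenization theory says about it.

Suppose that there are $\eps^{-3}$ holes per unit volume, each of capacity $q\eps^3$. Then $\A_\eps$ converges to $-\Delta+q$ in the strong resolvent sense. This goes back to Marchenko and Khruslov \cite{MK}, Rauch and Taylor \cite{RT}, and Cioranescu and Murat \cite{CM}. Randomly placed holes were first treated by Kac \cite{Kac}, who was motivated by scattering theory. For periodic holes, norm resolvent convergence was proved in \cite{CDR}. Khrabustovskyi and Post \cite{KP} obtained the rate $O(\eps)$, also in unbounded domains, and deduced estimates for semigroups and eigenvalues.

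Such estimates are taken at a fixed distance from the spectrum. They do not tell us how a wave travels through a large sample, or what the eigenfunctions of that sample look like. For random holes, $-\Delta+q$ is not even the right model for these questions. A hole has scattering cross section of order $\eps^6$, so a wave of energy $E>q$ loses its direction after a time $\tau_0\asymp\eps^{-3}$. One expects that it diffuses from then on, and that interference does not localize it. This is the crushed ice version of the quantum diffusion and extended states conjectures.

We prove both predictions on all scales that are polynomial in $1/\eps$. Let $L$ be the side of the sample. We obtain local operator estimates for $(\A_\eps-E-i\eta)^{-1}$ with $\eta$ almost as small as the level spacing $L^{-3}$ (Theorem~\ref{t1}). We identify the squared modulus of the Green function, in operator norm, with the resolvent of a diffusion operator whose coefficient is
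\[
\varkappa(E)=\frac{8\pi\sqrt{E-q}}{3q^2\eps^3}
\]
(Theorem~\ref{t2}). As consequences we get time-averaged diffusion up to time $\tau_0^N$ for every $N$ (Theorem~\ref{t3}), and complete delocalization of the eigenfunctions (Theorem~\ref{t4}). The holes may have any shape and may overlap.

The proof rests on an abstract scheme. We insert the holes one at a time and move the spectral parameter so as to cancel their mean effect. Along this flow we follow the Dirichlet form
\[
f\mapsto\frac12\iint|G(x,y)|^2(f(x)-f(y))^2\dd x\dd y
\]
of the Green function. It solves a Riccati equation, and every error in this equation is small \emph{relative to the form itself}. Relative errors only add up over the dyadic scales of $\eta$, of which there are $O(|\ln\eps|)$. The resulting diffusive spreading makes $G(x,y)$ small off the diagonal, which is in turn what is needed to bound the errors.

We now comment on related work and on the ideas taken from it.
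\begin{itemize}
\item Fluctuations in the random crushed ice problem in a fixed domain were studied in \cite{FOT,BF}. The complex effective potential in Theorem~\ref{t1} is the one predicted by Foldy \cite{Fo}.
\item For random potentials, the linear Boltzmann equation was derived on the scale of the mean free time $\tau_0$ in \cite{EY,EE,Mi}. Diffusion up to time $\tau_0^{1+c}$, for a small $c>0$, was proved in \cite{ESY,He}.
\item The closest result is due to Black, Drogin and Hern\'andez \cite{BDH}; see also \cite{Fu}. For the Gaussian Anderson model on $\Z^3$ they prove time-averaged diffusion almost up to $\tau_0^{10/9}$. They note that their approach is limited to $\tau_0^2$ without further renormalization, and they raise the problem of reaching superpolynomial times. We follow them in controlling recollisions by the $L^4$ norm of the Green function.
\item Arbitrary polynomial scales have been reached for random band matrices \cite{DYYY,LY}, following the work of Yau and Yin \cite{YY}. In those models the hopping terms are random, and the proofs use hierarchies of resolvent loops. We borrow from random matrix theory the flow with a moving spectral parameter \cite{SW,YY}, the idea of an equation for $|G|^2$ \cite{EKYY}, and the use of vanishing row sums to stabilize it \cite{YY}. To our knowledge, the closed estimate for the Dirichlet form, which replaces the hierarchy here, is new.
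\end{itemize}

\section{Setting of the problem and main results}\label{s2}

Let $D$ be a compact subset of the open unit ball in $\R^3$ such that
\[
q:=\capty(D)=\inf\Big\{\int|\nabla u|^2\dd x:\ u\in C_c^\infty(\R^3),\ u=1\text{ near }D\Big\}>0 .
\]
It is convenient to use $h:=\eps^3$ as the small parameter. We fix a compact interval $I\subset(q,\infty)$, a number $N\ge2$ (arbitrarily large) and a number $\beta\in(0,1/8]$ (arbitrarily small). Let
\[
\Tor=\R^3/L\Z^3,\qquad L\in\mathbb N,\qquad h^{-2}\le L\le h^{-N}.
\]
We tile $\Tor$ by unit cubes, denoted by $a,b$. Constants $C,c>0$ depend only on $D,I,N,\beta$, and $h$ is always small enough. An event holds \emph{with high probability} if, for every $A$, its probability is at least $1-h^A$ for small $h$, uniformly in $L$ and in any other parameters.

Let $X_\eps$ be a Poisson process on $\Tor$ of intensity $1/h$, and set
\[
\Omega_\eps:=\Tor\setminus\bigcup_{x\in X_\eps}(x+hD).
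\]
Each hole has capacity $q\eps^3$. Let $\A_\eps\ge0$ be the Dirichlet Laplacian in $\Omega_\eps$. Functions are extended by zero to the holes. In this way $G(z):=(\A_\eps-z)^{-1}$ becomes an operator in $L^2(\Tor)$; its kernel is denoted by $G(z;x,y)$. The symbol $\|\cdot\|$ stands for the operator norm in $L^2$.

We consider spectral parameters in
\[
\mathcal Z:=\{z=E+i\eta:\ E\in I,\ h^{-\beta}L^{-3}\le\eta\le h\}
\]
and put
\[
k=\sqrt{E-q},\qquad\nu=\frac k{4\pi},\qquad\lambda=q^2h,\qquad\gamma=\lambda\nu,\qquad\varkappa(E)=\frac{2k^2}{3\gamma}=\frac{8\pi k}{3q^2h}.
\]

The first result says that homogenization remains valid locally, almost down to the level spacing.

\begin{theorem}\label{t1}
With high probability, for all $z\in\mathcal Z$ and all unit cubes $a,b$,
\[
\big\|\one_a\big(G(z)-(-\Delta+q-i\gamma-z)^{-1}\big)\one_b\big\|\le Ch^{\beta/4}.
\]
\end{theorem}

The second result describes the intensity of the wave.

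\begin{theorem}\label{t2}
Let $\mathcal P(z)$ be the operator in $L^2(\Tor)$ with kernel $\eta\nu^{-1}|G(z;x,y)|^2$. With high probability, for all $z\in\mathcal Z$,
\[
\Big\|\mathcal P(z)-\Big(1-\frac{\varkappa(E)}{2\eta}\Delta\Big)^{-1}\Big\|\le C\Big(h^{\beta/8}+\frac\eta h\Big).
\]
\end{theorem}

We now pass to the Schr\"odinger group. Let $\chi$ be a real $C^1$ function supported in the interior of $I$, and let $U_t(x,y)$ be the kernel of $e^{-it\A_\eps}\chi(\A_\eps)$. Denote by $\mathcal Q_t$ the operator with kernel $|U_t(x,y)|^2$.

\begin{theorem}\label{t3}
With high probability, for all $\tau$ with $h^{-1}\le2\tau\le h^\beta L^3$,
\[
\bigg\|\frac1\tau\int_0^\infty e^{-t/\tau}\Big(\mathcal Q_t-\int_I\chi(E)^2\frac{\sqrt{E-q}}{4\pi^2}\,e^{t\varkappa(E)\Delta}\dd E\Big)\dd t\bigg\|\le C_\chi\Big(h^{\beta/8}+\frac1{h\tau}\Big).
\]
\end{theorem}

The last result concerns eigenfunctions.

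\begin{theorem}\label{t4}
With high probability, every normalized eigenfunction $\psi$ of $\A_\eps$ with eigenvalue in $I$ satisfies
\[
\|\psi\|_\infty^2\le Ch^{-\beta}L^{-3}.
\]
\end{theorem}

Every normalized function has $\|\psi\|^2_\infty\ge L^{-3}$, so this is optimal up to an arbitrarily small power of $h$.

\begin{remark}
The exponent $N$ is arbitrary, but it is fixed as $\eps\to0$. We do not prove diffusion for infinite time at fixed $\eps$, or the existence of absolutely continuous spectrum in $\R^3$. The exponents in the error terms are not optimized.
\end{remark}

In the next section we prove an abstract theorem under four local conditions. They are verified for the holes in Section~\ref{s4}.

\section{Abstract framework}\label{s3}

We write $(u,v)=\int uv$, without conjugation, and $\|\cdot\|_p$ for the norm of $L^p(\Tor)$. Kernels are identified with operators. Distances are taken on $\Tor$, a cube being represented by its centre. Put
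\[
r=1/\lfloor h^{-\beta}\rfloor,\qquad\delta=r^{1/4},\qquad\Lambda=|\ln h|,\qquad\text{so that}\quad h\le r^8=\delta^{32}.
\]
Divide the unit cubes into cubes of side $r$, called \emph{cells}. Let $\Pi$ be the orthogonal projection onto functions that are constant on cells. Let $\phi_x$ be $r^{-3}$ times the indicator of the cell containing $x$.

\subsection{The conditions and the abstract theorem}

Suppose that to each finite $X\subset\Tor$ there is assigned, measurably, a real self-adjoint operator $\A_X\ge0$ in a space $L^2(\Omega_X)$ with $\Omega_X\subset\Tor$. Suppose also that $\A_\emptyset=-\Delta$ on $\Tor$. For $u\in\dom\A_X$ put
\[
\|u\|_a^2=\|u\|_{L^2(a^*)}^2+\|\A_Xu\|^2_{L^2(a^*)},
\]
where $a^*$ is the cube of side $3$ concentric with $a$.

Fix $z=E+i\eta\in\mathcal Z$. For $s\in[0,1]$ let
\[
\Sigma=q-i\gamma,\qquad z_s=z-(1-s)\Sigma,\qquad\eta_s=\Im z_s=\eta+(1-s)\gamma .
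\]
Then $\eta_0\asymp h$, $L^{-3}\le r\eta_s$ and $\int_0^1h\eta_s^{-1}\dd s\le C\Lambda$. Given $(X,s)$, define
\begin{gather*}
G=(\A_X-z_s)^{-1},\qquad M=(-\Delta-z_0)^{-1},\qquad u_x=G\phi_x,\\
\G=\Pi G\Pi,\qquad\M=\Pi M\Pi,\qquad\se=\G-\M,\qquad\sd(x)=\se(x,x).
\end{gather*}
The kernel $\G(x,y)=(\phi_x,u_y)$ is symmetric. Since $\eta_0L\ge c/h$, the kernel of $M$ equals $e^{i\sqrt{z_0}|x-y|}/(4\pi|x-y|)+O(e^{-c/h})$. Hence
\begin{equation}\label{M}
\begin{gathered}
|\M(x,y)|\le\frac C{r+|x-y|},\qquad\Im\M(x,x)=\nu+O(r),\\
\M(x,y)=(1+O(r))\frac{e^{i\sqrt{z_0}|x-y|}}{4\pi|x-y|}+O(e^{-c/h})\quad\text{for }|x-y|\ge1 .
\end{gathered}
\end{equation}
For a function $Y$ of $(X,s)$ we write
\[
\jw Y=Y(X\cup\{w\},s)-Y(X,s),\qquad\cL Y=\partial_sY+h^{-1}\int_\Tor\jw Y\dd w .
\]

\begin{definition}
The pair $(X,s)$ is \emph{admissible} if each unit cube contains at most $2/h$ points of $X$ and $\sup_{x,y}|\se(x,y)|\le\delta$.
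\end{definition}

We impose four conditions. First, for all $X$ and $u\in\dom\A_X$,
\begin{equation}\tag{C$_1$}\label{C1}
\|u\|_{L^\infty(a)}+\|\nabla u\|_{L^2(a)}\le C\|u\|_a .
\end{equation}
Next, for every admissible pair there are bilinear forms $\cT_w$ ($w\in\Tor$) and $\cE_a$ on $\dom\A_X$ such that
\begin{equation}\label{forms}
(f,(\jw G)g)=-\cT_w(Gf,Gg),\qquad\Sigma\cdot(u,v)-h^{-1}\int_\Tor\cT_w(u,v)\dd w=\lambda\sum_a\cE_a(u,v),
\end{equation}
and such that, whenever $\|u\|_a,\|v\|_a\le1$,
\begin{gather}
|\cT_w(u,v)|\le Ch\qquad(w\in a),\tag{C$_2$}\label{C2}\\
\int_a\big|h^{-1}\cT_w(u,v)-q\,\Pi u(w)\,\Pi v(w)\big|\dd w\le Cr,\tag{C$_3$}\label{C3}\\
\Big|\cE_a(u,v)-\int_a\sd\;\Pi u\;\Pi v\Big|\le C\sqrt r.\tag{C$_4$}\label{C4}
\end{gather}

Let $\mathcal H$ be the space of real functions that are constant on cells, and $\mathcal H_0$ its subspace of functions with mean zero. We shall follow the kernels
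\[
\T(x,y)=|\G(x,y)|^2,\qquad\sS(x,y)=\G(x,y)^2
\]
and the symmetric operator
\[
(\D f)(x)=\int\T(x,y)(f(x)-f(y))\dd y,\qquad f\in\mathcal H .
\]
It annihilates constants and preserves $\mathcal H_0$. Below, $\T^2$, $\sS^2$ and $\D^2$ are squares of operators.

The comparison operators are Fourier multipliers on the lattice of cells, with frequencies $\xi\in(2\pi/L)\Z^3\cap[-\pi/r,\pi/r)^3$. Let $\ell=(2\Im\sqrt{z_0})^{-1}=(1+O(h))k/\eta_0$. For $\xi\neq0$ set
\[
p=\frac{\arctan\ell|\xi|}{\ell|\xi|},\qquad\theta=\frac p{\eta_0(1-p)},\qquad\B_s=\frac\nu{\eta_s(1+\eta_s\theta)},\qquad\sP_s=1-\frac{\eta_s}\nu\B_s=\frac{\eta_s\theta}{1+\eta_s\theta}.
\]
On constants put $\B_s=0$ and $\sP_s=1$. Negative powers of $\B_s$ are taken on $\mathcal H_0$. Since $\partial_s\eta_s=-\gamma=-\lambda\nu$, we have
\begin{equation}\label{ricc}
\partial_s\B_s=2\gamma\eta_s^{-1}\B_s-\lambda\B_s^2 .
\end{equation}

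\begin{theorem}\label{abs}
Assume \eqref{C1}--\eqref{C4}, and let $X$ be a Poisson process of intensity $1/h$. With high probability, $(X,1)$ is admissible and, at $s=1$,
\[
\|\eta\T-\nu\sP_1\Pi\|\le C\delta^{1/2}.
\]
\end{theorem}

The rest of this section is devoted to the proof.

\subsection{The comparison operators}

\begin{lemma}\label{lB}
We have
\begin{align}
c\eta_s^{-1}\min(1,|\xi|^2)&\le\B_s(\xi)\le C\eta_s^{-1},\label{B1}\\
\|\B_s^{-1/2}g\|_2^2&\le C\eta_s\|g\|_2^2+Ch\eta_s^2\|g\|_1^2&&(g\in\mathcal H_0),\label{B2}\\
\|\sP_sg\|_2^2&\le Cr\|g\|_2^2+Cr\eta_s\|g\|_1^2&&(g\in\mathcal H).\label{B3}
\end{align}
For $(X,s)=(\emptyset,0)$ we have $\|\B_0^{-1/2}\D\B_0^{-1/2}-1\|\le Cr$ on $\mathcal H_0$, and $\eta_0\|\sS\|\le Cr$.
\end{lemma}

\begin{proof}
Estimate \eqref{B1} follows from $1\le1+\eta_s\theta\le(1-p)^{-1}$. Next, $\theta\le Ch^{-1}((\ell|\xi|)^{-1}+(\ell|\xi|)^{-2})$. Thus $\theta\le Cr/h$ for $\ell|\xi|\ge1/r$, while
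\[
L^{-3}\sum_{0<\ell|\xi|<1/r}\theta(\xi)\le Ch^{-1}\ell^{-3}r^{-2}\le Ch .
\]
So $(g,\theta g)\le Crh^{-1}\|g\|_2^2+Ch\|g\|_1^2$ on $\mathcal H_0$. This gives \eqref{B2}. It also gives \eqref{B3}, because $\sP_s^2\le\eta_s\theta$ on $\mathcal H_0$ and the constant mode contributes at most $L^{-3}\|g\|_1^2\le r\eta_s\|g\|_1^2$.

Let $(X,s)=(\emptyset,0)$, so that $\G=\M$. The Fourier transform of $\varrho(x)=e^{-|x|/\ell}(4\pi|x|)^{-2}$ is $\ell p/4\pi$, and $\B_0=(1+O(h))\ell(1-p)/4\pi\asymp\ell\min(1,\ell^2|\xi|^2)$. By \eqref{M}, the symbol of $\D$ is
\[
(1+O(r))\,r^3\sum_{x\in r\Z^3,\ |x|\ge1}\varrho(x)(1-\cos\xi\cdot x)+O(\min(1,|\xi|^2)).
\]
For $|\xi|\le1$ we may replace the sum by the integral, with relative error $O(r)$. Indeed, across a cell $\varrho$ changes by a factor $1+O(r)$, and the cosine changes by $O(r|\xi|\min(1,|\xi||x|))$. For $|\xi|\ge1$, one summation by parts bounds the contribution of the cosine by $C\Lambda$, and $p=O(h)$. In both cases the symbol is $(1+O(r))\B_0$.

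Finally, by \eqref{M} and Schur's test, $\sS$ is within $Cr\ell$ of the convolution with $e^{2i\sqrt{z_0}|x|}(4\pi|x|)^{-2}$. The Fourier transform of this function is $\frac i{8\pi}\int_{-1}^1(2\sqrt{z_0}+t|\xi|)^{-1}\dd t=O(\Lambda)$.
\end{proof}

\subsection{Estimates for admissible pairs}

In this subsection $(X,s)$ is admissible. We write $g_{xa}=\|u_x\|_a$ and $\U(x,y)=\sum_ag_{xa}^2g_{ya}^2$.

\begin{lemma}\label{lap}
We have
\begin{gather}
\|\one_a(G-M)\one_b\|\le C\delta,\qquad\|\one_aG\one_b\|\le C,\label{loc}\\
\eta_s\int\T(x,y)\dd y=\nu+O(\delta),\qquad\|(1-\Pi)u_x\|_2^2\le Cr^2/\eta_s,\label{ward}\\
g_{xa}^2\le C\int e^{-|y-a|}\,\T(x,y)\dd y+Cr^{-3}e^{-|x-a|},\label{g1}\\
\sum_bg_{xb}^2\le C/\eta_s,\qquad\int g_{ya}^2\dd y\le C/\eta_s,\qquad g_{xa}\le Cr^{-3/2}.\label{g2}
\end{gather}
If $v=G\Pi\varphi$ and $\|\varphi\|_2\le1$, then
\begin{equation}\label{v}
\|v\|_b^2\le C\eta_s^{-1},\qquad\sum_a\|v\|_a^2\le C\eta_s^{-2},\qquad\sum_ag_{xa}^2\|v\|_a^2\le C\delta^2\eta_s^{-2}.
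\end{equation}
\end{lemma}

\begin{proof}
For $u=Gf$, condition \eqref{C1} and the Poincar\'e inequality on cells give
\begin{equation}\label{poinc}
\|(1-\Pi)u\|_{L^2(a)}\le Cr\|u\|_a,\qquad\|u\|_a\le C\|u\|_{L^2(a^*)}+C\|f\|_{L^2(a^*)} .
\end{equation}
Let $K=\max_{a,b}\|\one_aG\one_b\|$. By \eqref{poinc} and symmetry, $\|\one_a(G-\G)\one_b\|\le Cr(K+1)$. Since $\|\one_a\G\one_b\|\le C$, we get $K\le C$. The same argument applies to $M$, and \eqref{loc} follows.

The resolvent identity gives $\eta_s\|u_x\|_2^2=\Im\G(x,x)=\nu+O(\delta)$. Together with \eqref{poinc} and $\|\phi_x\|_2^2=r^{-3}\le C/\eta_s$, this proves \eqref{ward}. Also by \eqref{poinc},
\[
g_{xb}^2\le C\int_{b^*}\big(\T(x,y)+\phi_x(y)^2\big)\dd y+Cr^2\sum_{b'\subset b^*}g_{xb'}^2 .
\]
Multiply by $e^{-|a-b|}$, sum over $b$ and absorb the last term. This gives \eqref{g1}, and \eqref{g2} follows from \eqref{ward} and \eqref{M}.

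The first bound in \eqref{v} follows from $v=\int\varphi(y)u_y\dd y$ and \eqref{g2}. The second follows from $\|G\|\le1/\eta_s$. For the third, \eqref{g1} and \eqref{M} show that $g_{xa}\le C\delta$ if $|x-a|\ge1/\delta$. The other $O(\delta^{-3})$ cubes contribute at most $C\delta^{-3}r^{-3}\eta_s^{-1}\le C\delta^2\eta_s^{-2}$.
\end{proof}

We next compute the increments of $\G$. Put $J_w(x,y)=\jw\G(x,y)=-\cT_w(u_x,u_y)$. By \eqref{C1} and \eqref{C2}, for $w\in a$,
\begin{equation}\label{J}
|\G(x,w)|\le Cg_{xa},\qquad|J_w(x,y)|\le Ch\,g_{xa}g_{ya}.
\end{equation}
Hence \eqref{C3} gives the pointwise relations between kernels
\begin{equation}\label{ito}
h^{-1}\int|J_w|^2\dd w=\lambda\T^2+O(hr\U),\qquad h^{-1}\int J_w(x,y)^2\dd w=\lambda\sS^2(x,y)+O(hr\U(x,y)).
\end{equation}
Since $\partial_sG=\Sigma G^2$, identity \eqref{forms} and \eqref{C4} give
\begin{equation}\label{W}
\begin{gathered}
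\cL\G=\lambda\W,\qquad\W(x,y):=\sum_a\cE_a(u_x,u_y),\\
\W(x,y)=\int\G(x,w)\,\sd(w)\,\G(w,y)\dd w+O(\delta^2/\eta_s).
\end{gathered}
\end{equation}
Moreover $|\cE_a(u,v)|\le C\delta\|u\|_a\|v\|_a$. Testing against $\varphi(y)$ and using the second bound in \eqref{v}, we obtain for arbitrary real numbers $c_a$
\begin{equation}\label{key}
\int\Big|\sum_ac_a\cE_a(u_x,u_y)\Big|^2\dd y\le C\delta^2\eta_s^{-2}\sum_ac_a^2g_{xa}^2 .
\end{equation}
The same holds with the two arguments of $\cE_a$ exchanged. In particular,
\begin{equation}\label{W2}
\|\W(x,\cdot)\|_2\le C\delta\eta_s^{-3/2}.
\end{equation}

The next lemma will control the noise in $\D$ and $\sS$.

\begin{lemma}\label{lvar}
Let $F(x,y)$ be a real kernel and $\mathcal K(F)=\iint(\T+\eta_s\U)(x,y)F(x,y)^2\dd x\dd y$. Let $\psi_w(x)$ be either $\int\jw\T(x,y)F(x,y)\dd y$ or $\int\jw\sS(x,y)F(x,y)\dd y$. Then
\[
h^{-1}\int\big(\|\psi_w\|_2^2+h\eta_s\|\psi_w\|_1^2\big)\dd w\le Ch\,\delta^2\eta_s^{-2}\,\mathcal K(F).
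\]
\end{lemma}

\begin{proof}
Pointwise, $\jw\T=2\Re(\overline\G J_w)+|J_w|^2$ and $\jw\sS=2\G J_w+J_w^2$. Let $v_x=G\Pi\varphi_x$, where $\varphi_x=\overline{\G(x,\cdot)}F(x,\cdot)$ in the first case and $\varphi_x=\G(x,\cdot)F(x,\cdot)$ in the second. By bilinearity, $\int J_w(x,y)\varphi_x(y)\dd y=-\cT_w(u_x,v_x)$. So for $w\in a$,
\[
|\psi_w(x)|\le Ch\,g_{xa}\big(\|v_x\|_a+h\,b_{xa}\big),\qquad b_{xa}:=g_{xa}\int g_{ya}^2|F(x,y)|\dd y .
\]
We have $\int\|\varphi_x\|_2^2\dd x\le\mathcal K(F)$. By \eqref{v}, \eqref{g2} and the Cauchy--Schwarz inequality,
\[
\sum_a\int\big(\|v_x\|_a^2+b_{xa}^2\big)\dd x\le C\eta_s^{-2}\mathcal K(F).
\]
Another use of Cauchy--Schwarz gives $\int\|\psi_w\|_1^2\dd w\le Ch^2\eta_s^{-3}\mathcal K(F)$. The last bounds in \eqref{v} and \eqref{g2} give $\int\|\psi_w\|_2^2\dd w\le Ch^2(\delta^2+h^2r^{-3})\eta_s^{-2}\mathcal K(F)$.
\end{proof}

\subsection{Proof of Theorem~\ref{abs}}

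Take a Poisson process on $\Tor\times[0,1]$ of intensity $h^{-1}\dd w\dd s$, and let $X_s$ be the set of points that have arrived by time $s$. Then $X_1$ has the required law. We write $Y_s=Y(X_s,s)$. The following is a form of the matrix Freedman inequality \cite{AW,Tr}; we include the short proof.

\begin{lemma}\label{lconc}
Let $Y$ be $C^1$ in $s$, with values in the real or complex symmetric matrices of size $n\le h^{-C}$. Let $\sigma\le1$ be a stopping time. Suppose that for $s<\sigma$, all $w$ and all real unit vectors $f$,
\[
\|\jw Y\|\le\vartheta,\qquad h^{-1}\int|(\jw Y)f|^2\dd w\le\vartheta^2h/\eta_s .
\]
Then, with high probability, $\|Y_t-Y_0-\int_0^t\cL Y\dd s\|\le C\vartheta\Lambda^3$ for all $t\le\sigma$.
\end{lemma}

\begin{proof}
It suffices to treat real $Y$. Let $\mathcal M_t$ be the martingale $\pm(Y_t-Y_0-\int_0^t\cL Y\dd s)$, stopped at $\sigma$ and divided by $C\vartheta\Lambda^{1/2}$. For large $C$ its jumps $A_w$ satisfy $\|A_w\|\le1$, and $v_s:=\|h^{-1}\int A_w^2\dd w\|$ satisfies $\int_0^1v_s\dd s\le1$. By the Golden--Thompson inequality,
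\[
\tr e^{\mathcal M+A}\le\tr(e^{\mathcal M}e^A)\le\tr\big(e^{\mathcal M}(1+A+A^2)\big).
\]
Hence $\exp(-\int_0^tv_s\dd s)\tr e^{\mathcal M_t}$ is a supermartingale. By the maximal inequality, the probability that the largest eigenvalue of $\mathcal M_t$ ever exceeds $\Lambda^2$ is at most $ne^{1-\Lambda^2}$.
\end{proof}

Put $Z=\B_s^{-1/2}\D\B_s^{-1/2}-1$ on $\mathcal H_0$ and $\Phi(x)=\int|\se(x,y)|^4\dd y$. Let $\sigma$ be the infimum of the times $s$ at which $(X_s,s)$ is not admissible or one of the inequalities
\begin{equation}\label{boot}
\|Z_s\|\le\delta^{1/2},\qquad\eta_s\|\sS_s\|\le\delta^{1/2},\qquad\eta_s\max_x\Phi_s(x)\le\delta^3
\end{equation}
fails; set $\sigma=1$ if there is no such time. We shall show that, with high probability, these three bounds and the bound $|\se|\le\delta$ hold on the closed interval $[0,\sigma]$ with an extra factor $1/2$. The bound on the number of points in a cube holds for all $s$, except with probability $L^3e^{-c/h}$. By right continuity it then follows that $\sigma=1$ and that all the bounds hold at $s=1$.

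Note that $\T+\D$ is multiplication by $\int\T(x,y)\dd y$. So \eqref{ward} and the first inequality in \eqref{boot} imply
\begin{equation}\label{TP}
\|\eta_s\T-\nu\sP_s\Pi\|\le C\delta^{1/2}.
\end{equation}
At $s=1$ this is the assertion of the theorem.

Choose a set $\mathcal S\subset[0,1]$ of $O(\Lambda)$ times such that for each $s$ there is $t\in\mathcal S$ with $t\ge s$ and $\eta_s\le2\eta_t$. All estimates of increments below are for $s<\sigma$.

\emph{Step 1: the Dirichlet form.} Let $f\in\mathcal H_0$ with $(f,\B_sf)=1$, let $f_a$ be its mean over $a$, and let $F(x,y)=f(x)-f(y)$. Then $\iint\T F^2=2(f,\D f)\le4$. Write $f(x)-f_a=F(x,y)+(f(y)-f_a)$ and use \eqref{g1} and \eqref{ward}. This gives
\begin{equation}\label{osc}
\sum_a\int g_{xa}^2(f(x)-f_a)^2\dd x\le C\iint\T F^2+\frac C{\eta_s}\iint e^{-|x-y|}F^2\le C .
\end{equation}
In the last step we used \eqref{B1}: the form $\iint e^{-|x-y|}F^2$ has symbol at most $C\min(1,|\xi|^2)$. Now write $F(x,y)=(f(x)-f_a)-(f(y)-f_a)$ in each term of the sums defining $\U$ and $\W$. From \eqref{osc}, \eqref{g2} and \eqref{key} we obtain
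\begin{equation}\label{KF}
\mathcal K(F)\le C,\qquad\iint|\W|^2F^2\le C\delta^2\eta_s^{-2}.
\end{equation}

By \eqref{W}, \eqref{ito} and \eqref{KF},
\begin{align*}
\cL(f,\D f)&=\lambda\Re\iint\overline\G\,\W F^2+\frac1{2h}\iiint|J_w|^2F^2\\
&=\frac\lambda2\iiint\T(x,w)\T(w,y)F(x,y)^2\dd x\dd y\dd w+O(\delta h/\eta_s).
\end{align*}
Insert $F(x,y)=F(x,w)-F(y,w)$ and expand the square. By \eqref{ward}, the two squares contribute $2\lambda(\nu+O(\delta))\eta_s^{-1}(f,\D f)$. The mixed term contributes $-\lambda\|\D f\|_2^2$. Thus $\D$ solves \eqref{ricc} up to a relatively small error:
\begin{equation}\label{riccD}
\cL\D=2\gamma\eta_s^{-1}\D-\lambda\D^2+\mathcal R,\qquad\|\B_s^{-1/2}\mathcal R\B_s^{-1/2}\|\le C\delta h/\eta_s .
\end{equation}

We turn to the jumps. The function $(\jw\D)f\in\mathcal H_0$ is the function $\psi_w$ of Lemma~\ref{lvar}. That lemma, \eqref{B2} and \eqref{KF} give
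\begin{equation}\label{varD}
h^{-1}\int\|\B_s^{-1/2}(\jw\D)f\|_2^2\dd w\le C\delta^2h/\eta_s .
\end{equation}
For $\varphi\in\mathcal H$, apply \eqref{B2} to the mean-free part of $x\mapsto g_{xa}\varphi(x)$ and use \eqref{g2}. This yields $(f,g_{\cdot a}\varphi)^2\le C\eta_sr^{-3}\|\varphi\|_2^2$, that is, $\int g_{xa}^2f(x)^2\dd x\le C\eta_sr^{-3}$. By \eqref{J} and \eqref{g2}, it follows that $\iint|J_w|^2F^2\le Ch^2r^{-3}$. Therefore
\begin{equation}\label{jumpD}
\|\jw Z\|\le Chr^{-3/2}\le\delta .
\end{equation}

It remains to integrate \eqref{riccD}. The multiplier $\sC_s=\eta_s^2\B_s$ satisfies $\partial_s\sC_s=-\lambda\B_s\sC_s$, so it decreases in $s$. Fix $t\in\mathcal S$. For $s\le t$ put $O_s=\sC_t^{1/2}\sC_s^{-1/2}$, which is a contraction on $\mathcal H_0$, and
\[
Y=O_sZO_s=\eta_s^2\,\sC_t^{1/2}\sC_s^{-1}(\D-\B_s)\sC_s^{-1}\sC_t^{1/2}.
\]
Subtract \eqref{ricc} from \eqref{riccD}. In $\cL Y$ all terms linear in $\D-\B_s$ cancel, and we are left with
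\[
\cL Y=O_s\big(\B_s^{-1/2}\mathcal R\B_s^{-1/2}-\lambda Z\B_sZ\big)O_s .
\]
By \eqref{boot} and \eqref{B1}, $\|\cL Y\|\le C\delta h/\eta_s$. Also $\|Y_0\|\le Cr$ by Lemma~\ref{lB}. In view of \eqref{varD} and \eqref{jumpD}, Lemma~\ref{lconc} applies with $\vartheta=C\delta$ and gives $\|Y_s\|\le C\delta\Lambda^3$ for $s\le\min(t,\sigma)$. If $\eta_s\le2\eta_t$, then $\|O_s^{-1}\|^2\le2$. Letting $t$ run through $\mathcal S$, we conclude that
\[
\|Z_s\|\le C\delta\Lambda^3\le\tfrac12\delta^{1/2}\qquad(s\le\sigma).
\]

\emph{Step 2: the operator $\sS$.} By \eqref{W} and \eqref{ito}, the kernel of $\cL\sS$ is
\[
2\lambda\G(x,y)\W(x,y)+\lambda\sS^2(x,y)+O(hr\U(x,y)).
\]
We estimate the first and third terms by Schur's test, using \eqref{ward}, \eqref{W2} and \eqref{g2}, and the second by \eqref{boot}. This gives $\|\cL\sS\|\le C\delta h\eta_s^{-2}$. Schur's test and \eqref{J} also give $\|\jw\sS\|\le Chr^{-3/2}/\eta_s$. For $F(x,y)=f(y)$ we have $\mathcal K(F)\le C\|f\|_2^2/\eta_s$, so Lemma~\ref{lvar} yields
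\[
h^{-1}\int\|(\jw\sS)f\|_2^2\dd w\le C\delta^2h\eta_s^{-3}\|f\|_2^2 .
\]
Apply Lemma~\ref{lconc} to $\eta_t\sS$ on $[0,\min(t,\sigma)]$, for $t\in\mathcal S$, and use Lemma~\ref{lB} for the initial value. We obtain
\[
\eta_s\|\sS_s\|\le C\delta\Lambda^3\le\tfrac12\delta^{1/2}\qquad(s\le\sigma).
\]

\emph{Step 3: the $L^4$ norm.} Fix $x$. By \eqref{boot}, \eqref{M} and \eqref{g1}, and since $r^{-6}\le C\delta^3/\eta_s$,
\begin{equation}\label{g4}
\|\T(x,\cdot)\|_2^2+\sum_ag_{xa}^4\le C\delta^3/\eta_s .
\end{equation}
We now use the diffusive spreading. Apply \eqref{TP} and \eqref{B3} to $g=\T(x,\cdot)$, for which $\|g\|_1\le C/\eta_s$:
\[
\|\T^2(x,\cdot)\|_2^2\le C\eta_s^{-2}\big(\delta\|g\|_2^2+r\eta_s\|g\|_1^2\big)\le C\delta^4\eta_s^{-3}.
\]
Schur's test, \eqref{g2} and \eqref{g4} give $\|\U(x,\cdot)\|_2^2\le C\eta_s^{-3}$. By \eqref{ito}, the function $V(y)=h^{-1}\int|J_w(x,y)|^2\dd w$ therefore satisfies
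\[
\|V\|_2\le Ch\delta^2\eta_s^{-3/2}.
\]
Let $\varphi(y)=|\se(x,y)|^2\,\overline{\se(x,y)}$ and $v=G\varphi$. Then $\|\varphi\|_2\le\delta^{5/2}\eta_s^{-1/2}$, and
\[
\jw\Phi(x)=-4\Re\cT_w(u_x,v)+\zeta_w,\qquad|\zeta_w|\le C\int\big(|\se|^2|J_w|^2+|J_w|^4\big)(x,y)\dd y .
\]
Using \eqref{W}, \eqref{W2} and \eqref{J}, we get
\[
|\cL\Phi(x)|\le4\lambda\|\varphi\|_2\|\W(x,\cdot)\|_2+C\Phi(x)^{1/2}\|V\|_2+Ch^3r^{-6}\eta_s^{-2}\le C\delta^{7/2}h\eta_s^{-2}.
\]
Since $|\se|,|J_w|\le1$, we have $|\zeta_w|\le Ch^2g_{xa}^2/\eta_s$ for $w\in a$. Hence \eqref{C2}, \eqref{v} and \eqref{g4} give
\[
|\jw\Phi(x)|\le Chr^{-3}\eta_s^{-1},\qquad h^{-1}\int|\jw\Phi(x)|^2\dd w\le C\delta^7h\eta_s^{-3}.
\]
We have $\Phi_0=0$. Apply Lemma~\ref{lconc} with $\vartheta=C\delta^{7/2}$ to $\eta_t\Phi(x)$ on $[0,\min(t,\sigma)]$, for each cell and each $t\in\mathcal S$. This gives
\[
\eta_s\max_x\Phi_s(x)\le C\delta^{7/2}\Lambda^3\le\tfrac12\delta^3\qquad(s\le\sigma).
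\]

\emph{Step 4: the entries.} By \eqref{J} and \eqref{g4},
\[
|J_w(x,y)|\le Chr^{-3},\qquad h^{-1}\int|J_w(x,y)|^2\dd w\le C\delta^3h/\eta_s .
\]
Apply Lemma~\ref{lconc} to each entry of $\se$ and use \eqref{W}. With high probability, for all $x,y$ and all $t\le\sigma$,
\begin{equation}\label{entries}
\se_t(x,y)=\lambda\int_0^t\!\!\int\G_s(x,w)\,\sd_s(w)\,\G_s(w,y)\dd w\dd s+O(\delta^{3/2}\Lambda^3).
\end{equation}
On the diagonal this reads $\sd_t=\lambda\int_0^t\sS_s\sd_s\dd s+O(\delta^{3/2}\Lambda^3)$. Fix $m\ge2$, depending only on $N$ and $\beta$, such that $(L/r)^{3/m}\le\delta^{-1/4}$. The norm of $\eta_s\sS_s$ is at most $\delta^{1/2}$ in $L^2$ and at most $C$ in $L^\infty$. By interpolation it is at most $C\delta^{1/m}$ in $L^m$. Thus
\[
\sup_{t\le\sigma}\|\sd_t\|_m\le C\delta^{1/m}\Lambda\sup_{t\le\sigma}\|\sd_t\|_m+CL^{3/m}\delta^{3/2}\Lambda^3 .
\]
The first term on the right can be absorbed. Since $\sd_t$ is constant on cells,
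\[
\|\sd_t\|_\infty\le r^{-3/m}\|\sd_t\|_m\le C\delta^{5/4}\Lambda^3 .
\]
Inserting this in \eqref{entries} and using \eqref{ward}, we get $|\se_t(x,y)|\le C\delta^{5/4}\Lambda^4\le\delta/2$ for $t\le\sigma$.

Lemma~\ref{lconc} has been used at most $h^{-C}$ times, so all its conclusions hold together with high probability. Theorem~\ref{abs} is proved.\qed

\section{Proof of the main results}\label{s4}

From now on $\A_X$ is the Dirichlet Laplacian in $\Omega=\Omega_X=\Tor\setminus\bigcup_{x\in X}(x+hD)$. We verify \eqref{C1}--\eqref{C4} and then deduce the theorems of Section~\ref{s2}. Write $B_t(w)$ for the ball of radius $t$ about $w$, and
\[
D_w=w+hD,\qquad|u|_w^2=\int_{B_{2h}(w)}\big(|\nabla u|^2+h^{-2}|u|^2\big)\dd x .
\]

\subsection{Proof of \eqref{C1}}

Let $u\in H^1_0(\Omega)$ be real, and let $-\Delta u=F\in L^2$ in $\Omega\cap O$ for some open set $O$. Test the equation with $\zeta\min(1,u^\pm/t)$, where $0\le\zeta\in C_c^\infty(O)$, and let $t\to0$. This gives Kato's inequality
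\begin{equation}\label{kato}
-\Delta u^\pm\le|F|\one_\Omega\quad\text{in all of }O .
\end{equation}
The local maximum principle for subsolutions holds with an $L^2$ right-hand side in dimension three. Combining it with the Caccioppoli inequality, and treating real and imaginary parts separately, we obtain for $u\in\dom\A_X$
\begin{equation}\label{reg}
\|u\|_{L^\infty(a')}+\|\nabla u\|_{L^2(a')}\le C\|u\|_a,\qquad|u|_w\le C\sqrt h\,\|u\|_a\quad(w\in a).
\end{equation}
Here $a'$ is the cube of side $2$ concentric with $a$. The second bound comes from the Caccioppoli inequality on $B_{3h}(w)$. This proves \eqref{C1}.

We record one more consequence of \eqref{kato}. For $O=B_{2h}(x)$, test the positive measures $\Delta u^\pm+|F|\one_\Omega$ with a cut-off function. We find that $\Delta u$ is a measure in $O$, and that
\begin{equation}\label{charge}
|\Delta u|\big(B_h(x)\big)\le Ch\sup_O|u|+Ch^3\sup_{O\cap\Omega}|F| .
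\end{equation}

\subsection{Proof of \eqref{C2}}

Let $(X,s)$ be admissible. The proof of \eqref{loc} used only \eqref{C1}, so $\|\one_aG\one_b\|\le C$. Put $R=(\A_X+1)^{-1}$. By the maximum principle, $0\le R(x,y)\le Ce^{-|x-y|}/|x-y|$. The identity
\begin{equation}\label{RGR}
G=R+(z_s+1)R^2+(z_s+1)^2RGR
\end{equation}
therefore gives
\begin{equation}\label{Gpt}
|G(x,y)|\le C\big(1+|x-y|^{-1}\big).
\end{equation}

Let $\mathcal N$ be the space of bounded functionals on $H^1_0(\Omega)$ that vanish on $H^1_0(\Omega\setminus D_w)$. Its norm is given by $\|Q\|_*^2=(\overline Q,RQ)$. Multiplying the test function by a cut-off at scale $h$, we see that
\begin{equation}\label{Qv}
|(Q,v)|\le C\|Q\|_*|v|_w\qquad(Q\in\mathcal N).
\end{equation}
By duality and \eqref{reg}, it follows that $\|RQ\|_{L^2(b)}\le C\sqrt h\,e^{-|b-w|}\|Q\|_*$. Then \eqref{RGR} shows that $(\overline Q,GQ)=(1+O(h))\|Q\|_*^2$ on $\mathcal N$.

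By the Lax--Milgram lemma, for each $v\in H_0^1(\Omega)$ there is a unique $Q_v\in\mathcal N$ such that $v-GQ_v$ is annihilated by $\mathcal N$. This means that $v-GQ_v\in H^1_0(\Omega\setminus D_w)$. Moreover $\|Q_v\|_*\le C|v|_w$. Define
\begin{equation}\label{Tw}
\cT_w(u,v)=(Q_v,u),\qquad\text{so that}\qquad|\cT_w(u,v)|\le C|u|_w|v|_w .
\end{equation}
If $v=Gg$, then $v-GQ_v$ is the weak solution of $(\A_{X\cup\{w\}}-z_s)u=g$. This proves the first identity in \eqref{forms}. Condition \eqref{C2} follows from \eqref{reg}.

\subsection{Proof of \eqref{C3} and \eqref{C4}}

Let $\Gamma$ be convolution with $1/(4\pi|x|)$, used in a Euclidean chart around $w$. By the formula for the kernel of $M$,
\begin{equation}\label{ew}
e_w:=(\phi_w,(G-\Gamma)\phi_w)=i\nu+\sd(w)+O(r).
\end{equation}
We measure the influence of the neighbouring holes by
\[
\omega(w)=\sqrt r+h\sum_{x\in X\cap B_3(w)}\frac r{|x-w|^2\,(|x-w|+r)} .
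\]
Since a unit cube contains at most $2/h$ points,
\begin{equation}\label{om}
\int_a\omega\dd w\le\sqrt r+Cr|\ln r|\le C\sqrt r .
\end{equation}
Suppose that $\dist(w,X)\ge10h$. Then $\mathcal N$ is the space of $H^{-1}$ distributions supported in $D_w$. By \eqref{Qv} and the Sobolev inequality, $\|Q\|_*^2\asymp(\overline Q,\Gamma Q)$ and $|(Q,1)|\le C\sqrt h\,\|Q\|_*$.

\begin{lemma}\label{lreg}
If $\dist(w,X)\ge10h$ and $Q,Q'\in\mathcal N$ have norm at most one, then
\[
(Q',(G-\Gamma)Q)=e_w\,(Q',1)(Q,1)+O(h\,\omega(w)).
\]
\end{lemma}

\begin{proof}
Let $S$ be either $h^{-1/2}Q$ or $\phi_w$, and let $v=(G-\Gamma)S$. It suffices to prove
\begin{equation}\label{move}
\big|(Q'-(Q',1)\phi_w,\,v)\big|\le C\sqrt h\,\omega(w).
\end{equation}
Indeed, the first choice of $S$ allows us to replace $Q'$ by $(Q',1)\phi_w$. By symmetry of $G-\Gamma$, the second choice then allows us to replace $Q$ by $(Q,1)\phi_w$.

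Put $\Psi=\Gamma(Q'-(Q',1)\phi_w)$, the potential of a neutral charge supported in $B_{2r}(w)$. Let $\rho=|x-w|$. For $4h\le\rho\le3$, estimates \eqref{Gpt} and \eqref{Qv}, with the Caccioppoli inequality on $B_{3h}(w)$, give
\[
|GS(x)|+|\Gamma S(x)|\le\frac C\rho,\qquad|\Psi(x)|\le\frac{C\sqrt h\,r}{\rho(\rho+r)} .
\]
For $1\le\rho\le2$ we also have $|\nabla\Psi|\le C\sqrt h\,r$. On $B_{4h}(w)$, the Sobolev inequality and \eqref{RGR} bound the $L^6$ norms of $\Psi$ and $\sqrt h\,GS$ by $C$. So the integral of $|\Psi\,GS|$ over this ball is $O(h^{3/2})$.

Let $\zeta\in C_c^\infty(B_2(w))$ be equal to one on $B_1(w)$. The pairing in \eqref{move} equals
\[
(-\zeta\Delta\Psi,v)=(\zeta\Psi,-\Delta v)+(2\nabla\zeta\cdot\nabla\Psi+\Psi\Delta\zeta,\,v).
\]
The last term is $O(\sqrt h\,r)$. Outside the holes, $-\Delta v=z_sGS$, which contributes $O(\sqrt h\,r|\ln r|)$. On a ball $B_h(x)$ with $x\in X$ that meets $B_2(w)$, estimate \eqref{charge} shows that $\Delta v$ has total variation at most $Ch/|x-w|$. Multiplying by the bound for $\Psi$ and summing over $x$, we obtain \eqref{move}.
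\end{proof}

Define $Q_v^0$ and $\cT_w^0$ like $Q_v$ and $\cT_w$, but for the single hole $D_w$ in $\R^3$ and with $\Gamma$ in place of $G$. The form $\cT^0_w$ is symmetric and satisfies the bound in \eqref{Tw}. The charge $Q_1^0$ is the equilibrium measure of $D_w$. Thus $Q_1^0=hq\mu_w$, where the probability measures $\mu_w$ are translates of one another. We write $\mu_w(u)=\int u\dd\mu_w$, using quasi-continuous representatives. The equilibrium potential is bounded by one, which gives the standard trace inequality $h\mu_w(|u|^2)\le C|u|_w^2$.

Both forms
\[
\cT_w^0(u,v)-hq\,\mu_w(uv),\qquad h\big(\mu_w(u)\mu_w(v)-\mu_w(uv)\big)
\]
are bounded by $C|u|_w|v|_w$ and vanish when one argument is constant. By the Poincar\'e inequality they are bounded by $C\alpha_w$, where
\[
\alpha_w=\|\nabla u\|_{L^2(B_{2h}(w))}\|\nabla v\|_{L^2(B_{2h}(w))}.
\]

Now let $w\in a$ and $\|u\|_a,\|v\|_a\le1$. By \eqref{reg}, $|u|_w,|v|_w\le C\sqrt h$ and $\int_a\alpha_w\dd w\le Ch^3$. If $\dist(w,X)\ge10h$, then the definitions and Lemma~\ref{lreg} give
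\[
\cT_w(u,v)-\cT_w^0(u,v)=-(Q_u^0,(G-\Gamma)Q_v)=-e_w\,hq\,\mu_w(u)\,(Q_v,1)+O(h^2\omega).
\]
The same formula with $u=1$ near $w$ shows that $(Q_v,1)=hq\mu_w(v)+O(h^2(1+\omega))$. Consequently
\begin{equation}\label{exp}
h^{-1}\cT_w(u,v)=(q-\lambda e_w)\,\mu_w(uv)+O\big(h^{-1}\alpha_w+h\,\omega(w)\big).
\end{equation}
If $\dist(w,X)<10h$, then $h\omega(w)\ge c$, and \eqref{exp} follows directly from \eqref{C2} and \eqref{reg}. So \eqref{exp} holds for all $w\in a$. By \eqref{om}, its remainder has norm $O(h\sqrt r)$ in $L^1(a)$. Furthermore, by \eqref{reg} and the Poincar\'e inequality,
\begin{equation}\label{avg}
\int_a\big|\mu_w(uv)-\Pi u(w)\Pi v(w)\big|\dd w\le C(h+r).
\end{equation}
This proves \eqref{C3}. Finally, define
\[
\cE_a(u,v)=\lambda^{-1}\int_a\big(\Sigma\,\mu_w(uv)-h^{-1}\cT_w(u,v)\big)\dd w .
\]
The second identity in \eqref{forms} holds because $\int_\Tor\mu_w(uv)\dd w=(u,v)$. Since $\Sigma=q-i\lambda\nu$, formula \eqref{exp} gives
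\[
\cE_a(u,v)=\int_a(e_w-i\nu)\,\mu_w(uv)\dd w+O(\sqrt r).
\]
Condition \eqref{C4} now follows from \eqref{ew} and \eqref{avg}.

\subsection{Proof of Theorems~\ref{t1} and~\ref{t2}}

Since $\|R(x,\cdot)\|_2\le C$, the kernel of a function $f(\A_\eps)$ satisfies
\begin{equation}\label{rows}
\sup_x\|f(\A_\eps)(x,\cdot)\|_2\le C\sup_{t\ge0}(1+t)|f(t)| .
\end{equation}
By \eqref{rows} and Schur's test, all operators in the two theorems are Lipschitz in $z\in\mathcal Z$ with constant $h^{-C}$. A union bound over a net of polynomial size therefore reduces both theorems to a fixed $z$. We work on the event of Theorem~\ref{abs}, with $s=1$. Theorem~\ref{t1} is then the first estimate in \eqref{loc}.

For Theorem~\ref{t2} we have to remove the averaging over cells. Write $G(x,\cdot)=R_x+(z+1)GR_x$ with $R_x=R(x,\cdot)$. By \eqref{loc}, $\eta\|GR_x\|_2^2=\Im(R_x,GR_x)\le C$. Together with \eqref{poinc} this gives
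\begin{equation}\label{rowG}
\|G(x,\cdot)\|_2\le C\eta^{-1/2},\qquad\|(1-\Pi)G(x,\cdot)\|_2\le Cr\eta^{-1/2}.
\end{equation}
In the decomposition $G-\G=G(1-\Pi)+(1-\Pi)G\Pi$, the first kernel has rows of norm $O(r\eta^{-1/2})$ in $L^2$. By \eqref{ward}, the second has columns of the same size. All rows and columns of $|G|+|\G|$ have norm $O(\eta^{-1/2})$. The Cauchy--Schwarz inequality now gives $\|\nu\mathcal P(z)-\eta\T\|\le Cr$. Hence
\[
\|\mathcal P(z)-\sP_1\Pi\|\le C\delta^{1/2}\le Ch^{\beta/8}.
\]

It remains to compare symbols. With $y=\ell|\xi|$ and $A=\eta_0/\eta$,
\[
\sP_1(\xi)^{-1}=1+A\Big(\frac y{\arctan y}-1\Big),\qquad b(\xi)^{-1}:=1+\frac{\varkappa|\xi|^2}{2\eta}=1+(1+O(h))\frac{\eta_0}\gamma\,\frac{Ay^2}3 .
\]
Here $\eta_0/\gamma=1+O(\eta/h)$ and $y/\arctan y-1=y^2/3+O(y^4)$. For $y\ge1$ both symbols are $O(1/A)$. It follows that $|\sP_1(\xi)-b(\xi)|\le C(h+\eta/h)$ for all $\xi$. Finally, $b=O(h^2)$ for $|\xi|\ge1$, and $\Pi=1+O(r)$ on functions with frequencies $|\xi|\le1$. So the multipliers with symbol $b$ on the lattice of cells and on $\Tor$ differ by $O(r)$ in norm. Theorem~\ref{t2} is proved.\qed

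\subsection{Proof of Theorems~\ref{t3} and~\ref{t4}}

Put $\eta=1/(2\tau)$. By Plancherel's theorem,
\[
\frac1\tau\int_0^\infty e^{-t/\tau}|U_t(x,y)|^2\dd t=\frac\eta\pi\int_\R\big|\big(G(E+i\eta)\chi(\A_\eps)\big)(x,y)\big|^2\dd E .
\]
By \eqref{rows} and Schur's test, the energies $E\notin I$ contribute an operator of norm $O(\eta)$. For $E\in I$, the symmetric kernel of $G(E+i\eta)(\chi(\A_\eps)-\chi(E))$ has rows bounded in $L^2$, again by \eqref{rows}. In view of \eqref{rowG}, replacing $\chi(\A_\eps)$ by $\chi(E)$ changes the operator by $O(\eta^{1/2})$. What remains is
\[
\int_I\chi(E)^2\,\frac\nu\pi\,\mathcal P(E+i\eta)\dd E .
\]
Theorem~\ref{t3} now follows from Theorem~\ref{t2} and the identity
\[
(1-\tau\varkappa\Delta)^{-1}=\frac1\tau\int_0^\infty e^{-t/\tau}e^{t\varkappa\Delta}\dd t .
\]

Finally, let $\A_\eps\psi=E\psi$ with $E\in I$ and $\|\psi\|_2=1$, and take $\eta=h^{-\beta}L^{-3}$. By the spectral theorem, the orthogonal projection onto $\psi$ is bounded above by $\eta\Im G(E+i\eta)$. Theorem~\ref{t1} holds for all energies simultaneously, so
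\[
\|\psi\|_{L^2(a)}^2\le\eta\,\|\one_aG(E+i\eta)\one_a\|\le C\eta
\]
for every unit cube $a$. Condition \eqref{C1} gives $\|\psi\|_\infty^2\le C\eta$. Theorem~\ref{t4} is proved.\qed

\end{document}
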